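\documentclass[a4paper,11pt]{amsart}
\usepackage[left=2.7cm,right=2.7cm,top=3.5cm,bottom=3cm]{geometry}
\usepackage{amsthm,amssymb,amsmath}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\T}{\mathbb T}
\newcommand{\B}{\mathbf B}
\newcommand{\bt}{\mathbf t}
\newcommand{\be}{\mathbf e}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fl}{\mathfrak l}
\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
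\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cQ}{\mathcal Q}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\GSO}{GSO}
\DeclareMathOperator{\M}{M}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\res}{res}
\newcommand{\smallmat}[4]{\bigl(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\bigr)}

\begin{document}

\title[Rationality of Darmon points]{Rationality of Darmon points for ring class characters of order dividing four}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Darmon points are $p$-adic points on an elliptic curve $E/\Q$ which are expected to be defined over ring class fields of a real quadratic field $F$. By work of Bertolini--Darmon, Mok and Longo--Martin--Hu, this is known for their twists by quadratic characters satisfying a sign condition. We prove it, with no sign condition, for every ring class character $\chi$ of order $1$, $2$ or $4$ whose conductor is prime to that of $E$. We also show that the twisted point has infinite order exactly when $L'(E/F,\chi,1)\neq0$. For characters of order $4$ the field of definition is not abelian over $\Q$.
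\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In \cite{Dar}, H. Darmon attached to a real quadratic field a collection of local points on elliptic curves, now called \emph{Stark--Heegner points} or \emph{Darmon points}. He conjectured that they share the main properties of Heegner points: they should be defined over ring class fields, obey a Shimura reciprocity law, and detect the non-vanishing of central derivatives of $L$-functions. The points are defined by $p$-adic integration, and nothing in the definition suggests that they are algebraic.

The setting is as follows. Let $E/\Q$ be an elliptic curve of conductor $N=Mp$, where $p\nmid M$ is an odd prime, and let $f_E$ be its newform. Let $F$ be a real quadratic field of discriminant $D$ in which $p$ is inert and the primes dividing $M$ split. For $c$ prime to $N$, write $H_c^+$ for the strict ring class field of conductor $c$ and $G_c^+=\Gal(H_c^+/F)$. We fix embeddings of $\bar\Q$ in $\C$ and $\bar\Q_p$, so that $H_c^+\subset F_p$. The Darmon points $P_c^\sigma\in E(F_p)\otimes\Q$ of conductor $c$ are indexed by $\sigma\in G_c^+$, and depend on the choice of the even or the odd modular symbol of $f_E$. If $\chi$ is a primitive character of $G_c^+$, cutting out the field $H_\chi$, we use the symbol with the parity of $\chi$ and put
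\[P_\chi=\sum_{\sigma\in G_c^+}\chi^{-1}(\sigma)P_c^\sigma\in E(F_p)\otimes\Q(\chi).\]

The known rationality results concern quadratic $\chi$, for which $\Ind_F^\Q\chi$ is a sum $\chi_1\oplus\chi_2$ of Dirichlet characters. They all assume that
\begin{equation}\label{sign}
\chi_1(-M)=-w_M,
\end{equation}
where $w_M$ is the Atkin--Lehner sign of $f_E$ at $M$. Bertolini and Darmon \cite{BD09} treated $c=1$ when $E$ has a second multiplicative prime, and Mok \cite{Mok21} removed the need for that prime. Longo, Martin and Hu \cite{LMH} allowed $c$ odd and prime to $DN$. (Condition \eqref{sign} is not displayed in their introduction, but it is a hypothesis of their Theorem 5.2.) These proofs differentiate a $p$-adic $L$-function along a Hida family. The derivative sees only one Frobenius eigencomponent of $P_\chi$, which is zero when \eqref{sign} fails, and Mok points out that the condition seems intrinsic to the method. If $N=p$, for instance, it excludes all even characters, including the trivial one. For non-quadratic $\chi$, Darmon--Rotger \cite{DR} and Bertolini--Seveso--Venerucci \cite{BSV} relate the same eigencomponent to a Selmer class, but do not obtain a rational point.

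Our aim is to remove \eqref{sign} and the extra conditions on $c$, and to go beyond quadratic characters.

\begin{theorem}\label{main}
Let $c$ be prime to $N$ and let $\chi$ be a primitive character of $G_c^+$ with $\chi^4=1$.
\begin{enumerate}
\item The point $P_\chi$ is the image of a global point $\mathbf P_\chi\in E(H_\chi)\otimes\Q(\chi)$, which lies in the sum of the $\chi$- and $\chi^{-1}$-eigenspaces.
\item One has $\mathbf P_\chi\neq0$ if and only if $L'(E/F,\chi,1)\neq0$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor}
If the exponent of $G_c^+$ divides $4$, then every Darmon point of conductor $c$ belongs to $E(H_c^+)\otimes\Q$. If it divides $2$, these points satisfy the Shimura reciprocity law.
\end{corollary}

The proof does not use Hida families. We choose a second real quadratic field $F'$ and intersect closed geodesics attached to $F$ and $F'$. This gives elements of $FF'$ whose $p$-adic logarithms converge to that of $P_\chi$. They can be expressed through orbital integrals which depend only on a two-dimensional Artin representation $\rho$ of the third quadratic subfield of $FF'$. When $\chi^4=1$ we can arrange that $\rho$ is also induced from a quartic CM field, and then the same limits compute logarithms of Heegner points. For quadratic $\chi$ we see this from CM values of modular functions. For $\chi$ of order $4$ we use the $p$-adic uniformization of Shimura curves over a real quadratic field.

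\begin{remark}
The full conjecture remains open. For $\chi$ of order $4$ the reciprocity law predicts that $\mathbf P_\chi$ lies in a single eigenspace, and we do not prove this. For other orders $\rho$ is not induced from a CM field by our construction.
\end{remark}

\begin{remark}
Several ideas used below have appeared elsewhere. Products over intersections of geodesics, and their relation with Hilbert modular forms of weight one, come from Darmon--Vonk \cite{DV} and Darmon--Pozzi--Vonk \cite{DPV}. On the CM side this relation goes back to Gross--Zagier \cite{GZ85}, and Daas \cite{Daas} gave a $p$-adic version. Coincidences between real and imaginary theta series go back to Hecke, and we compare orbital integrals in the manner of Jacquet \cite{Jac}. Lemma \ref{arch} is close in spirit to the use of surfaces bounded by geodesics in \cite{DIT}, and to the formulas of Li \cite{Li} and Bruinier--Li--Yang \cite{BLY} for CM values of Green functions. The limit in \S\ref{quadratic} is related to the $p$-adic study of Borcherds products in \cite{BO}.
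\end{remark}

\section{Darmon points}\label{sec2}

Let $\chi$ be as in Theorem \ref{main} and let $w=\pm1$ be its sign at the real places. We speak of the \emph{quadratic case} if $\chi^2=1$, and of the \emph{quartic case} otherwise.

We write $\ln$ for the real logarithm, $\log$ for the $p$-adic logarithm with $\log p=0$, and $\Fr$ for the Frobenius of $F_p$. Tate's uniformization gives an injection $\log_E:E(F_p)\otimes\Q\to F_p$. The character of a quadratic field $K$ is $\eta_K$. A hat denotes finite adeles, and a superscript $p$ omits the component at $p$.

Cycles and test functions have coefficients in a second copy $\Omega$ of $\bar\Q$. All constructions are made over $\Q$ and extended by linearity. They thus take values in $\Omega\otimes F_p$, $\Omega\otimes\R$ or $\Omega\otimes\bar\Q^\times$, the last written additively. Logarithms and Galois automorphisms act on the second factor, and each limit involves a single number field of coefficients. Haar measures give rational volumes to compact open subgroups. The letter $\kappa$ denotes a non-zero rational number independent of the index $n$, not always the same one. Finally, $\cM$ is the sum of the $\chi^{\pm1}$-eigenspaces of $\Omega\otimes E(H_\chi)$.

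\subsection{Automorphic preliminaries}
Twisting $E$ by $F$ does not change $E/F$. On the cohomology of modular curves it amounts to multiplication by $\eta_F\circ\det$, which is invariant under $\hat F^\times$. We therefore assume that $E$ has \emph{split} multiplicative reduction at $p$, keeping the original meaning of $N$, $M$ and $f_E$. If $\pi$ is the automorphic representation of $E$, then $\pi_p$ is Steinberg and $\pi_\ell$ is a principal series for $\ell\nmid N$.

In the quadratic case, number $\chi_1,\chi_2$ so that $L(E,\chi_2,s)$ has sign $-1$, and put $e=\chi_2(p)$, $A=\Q$ and $\eta_A=1$. In the quartic case, $\chi^2$ cuts out a real biquadratic field. Let $A$ be its quadratic subfield in which $p$ splits. The image of $\Ind_F^\Q\chi$ is dihedral of order $8$, and $\Ind_F^\Q\chi=\Ind_A^\Q\psi$ for a quadratic character $\psi$ of $A$. In this case $e$ denotes an arbitrary sign. In both cases $\chi^2=\eta_A\circ\Nm$. Let $\pi_A$ be the base change of $\pi$ to $A$.

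We use the Hecke operators $T_\fl$, where $\fl$ is a prime of $A$ above a rational prime $\ell$ which splits completely in $A$ and avoids a finite set $S$. On objects over $\Q$, $T_\fl$ acts as $T_\ell$. We only consider forms and classes invariant under the centre. By the Chebotarev theorem, the eigenvalues of the $T_\fl$ single out $\pi_A$ over $A$, and the pair $\pi$, $\pi\otimes\eta_A$ over $\Q$. We call the corresponding subspace the \emph{$\pi$-part}.

Given finitely many finite-dimensional spaces of such forms or classes, there is a rational polynomial $\bt$ in the $T_\fl$ which is the identity on the $\pi$-parts and kills the other generalized eigenspaces. We call $\bt$ a \emph{projector}. A cycle or test function is \emph{projected} if it is obtained by applying a high power of a projector for all the spaces of its level that occur below.

We shall use the theorems of Waldspurger \cite{Wal} and Yuan--Zhang--Zhang \cite{YZZ}, together with the local dichotomy and multiplicity one theorems recalled in \cite[Chapter 1]{YZZ}, in the following form.

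\begin{theorem}\label{periods}
Let $K/A$ be a quadratic extension, totally real or CM, split above $M$ and unramified above $p$. Let $\theta$ be a finite order Hecke character of $K$, trivial on $\A_A^\times$ and unramified above $p$. Let $\Sigma$ be the set of places of $A$ above $p\infty$ which do not split in $K$. Then $L(E/K,\theta,s)$ has sign $(-1)^{|\Sigma|}$, and the following hold for quaternion algebras containing $K$.
\begin{enumerate}
\item The $\theta$-period is non-zero on the Jacquet--Langlands transfer of $\pi_A$ if and only if the algebra is ramified exactly at $\Sigma$ and $L(E/K,\theta,1)\neq0$.
\item If $K$ is CM, the $\theta$-weighted CM divisors on the Shimura curves of the algebra have non-zero image under some parametrization of $E$ if and only if the finite ramified places are those in $\Sigma$ and $L'(E/K,\theta,1)\neq0$.
\end{enumerate}
\end{theorem}

These functionals are products of local ones. At a split place the local functional is a zeta integral. Above $p$ it is therefore non-zero on the Iwahori vector of any edge in the apartment of $K$, and at a split real place it is non-zero on the vector of weight $2$.

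\subsection{Toric cycles}\label{cycles}
Let $U_0=\GL_2(\Z_p)$ and let $U_1$ be the subgroup of matrices which are upper triangular modulo $p$. They fix, respectively, a vertex $o$ of the Bruhat--Tits tree and an oriented edge $\be$ starting at $o$. Let $B/\Q$ be an indefinite quaternion algebra with $B_p=\M_2(\Q_p)$. For a sufficiently small level $U^p$ and $j=0,1$ put
\[Y_j=B^\times\backslash\cH^\pm\times\hat B^\times/U^pU_j=B_+^\times\backslash\cH\times\hat B^\times/U^pU_j.\]
A point $[z,g]$ of $Y_0$ carries the vertex $g_po$, and a point of $Y_1$ carries the edge $g_p\be$. Let $Y_{n+1}$ be the covering whose points carry a non-backtracking path of length $n+1$. The first vertex and the last edge give maps $\mathrm{pr}:Y_{n+1}\to Y_0$ and $\mathrm{last}:Y_{n+1}\to Y_1$. Since $\pi_p$ is Steinberg, the homology of $Y_0$ has no $\pi$-part, and reversal of edges acts by $-1$ on the $\pi$-part for $Y_1$.

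Let $K\subset B$ be a quadratic field. If $K$ is imaginary with fixed point $z$, a finitely supported function $m$ on $K^\times\backslash\hat B^\times/U^pU_j$ defines the divisor $\sum m(g)[z,g]$. If $K$ is real, the group $K^+$ of elements of positive norm has an oriented axis $\fc\subset\cH$. The image of $\fc\times\{g\}$ is a closed geodesic, so a function on $K^+\backslash\hat B^\times/U^pU_j$ defines a $1$-cycle. We say that $m$ has \emph{type} $\theta$ if $m(tg)=\theta(t)^{-1}m(g)$ for $t\in\hat K^\times$.

We shall meet pairs of quadratic fields $K_1,K_2\subset B$ with ring class characters $\theta_1,\theta_2$, where $p$ is inert in $K_1$ and split in $K_2$, $\theta_{1,p}=1$ and $\theta_{2,p}=e^{\ord_p\Nm}$. We arrange that $K_{1,p}^\times$ fixes $o$. The group $K_{2,p}^\times$ preserves an apartment $\cA$, whose ends are spanned by eigenvectors $y_+,y_-\in\Q_p^2$. Let $m,m'$ be functions on $\hat B^{p,\times}/U^p$ of types $\theta_1,\theta_2$, finitely supported modulo the two tori. We extend them to $\hat B^\times$ as follows:
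\begin{align*}
C&:\quad m(g^p)\cdot\mathbf 1[g_po=o]&&\text{on }Y_0,\\
C'_n&:\quad m'(g^p)\,e^{n+\ord_p\det g_p}\cdot\mathbf 1[\dist(g_po,\cA)\le n]&&\text{on }Y_0,\\
C'_\pm&:\quad m'(g^p)\,e^{\ord_p\det g_p}\cdot\mathbf 1[g_p\be\text{ lies in $\cA$ and points to }y_\pm]&&\text{on }Y_1.
\end{align*}
A path whose last edge lies in $\cA$ and points to $y_\pm$ is the beginning of the ray from its first vertex $v$ to $y_\pm$. Such a path of length $n+1$ exists exactly when $\dist(v,\cA)\le n$. Moreover, reversal of edges takes $C'_+$ to $eC'_-$. Hence
\begin{equation}\label{paths}
C'_n=\mathrm{pr}_*\mathrm{last}^*C'_+=\mathrm{pr}_*\mathrm{last}^*C'_-,\qquad [C'_-]=-e[C'_+]\ \text{ in the $\pi$-part}.
\end{equation}
Here brackets denote classes in homology or in the Picard group. In the imaginary case we write $Z,Z'_n,Z'_\pm$ for these cycles.

\subsection{Measure-valued modular symbols}\label{measures}
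Let $\cO$ be the ring of integers of $F_p$. Let $\cE$ be the $\GL_2(\Q_p)$-module of continuous functions $h:\Q_p^2\setminus\{0\}\to\cO$ satisfying
\[h(uy)=h(y)+\deg(h)\log u\qquad(u\in\Q_p^\times)\]
for some $\deg(h)\in\cO$. The kernel of $\deg$ consists of the continuous functions on $\mathbb P^1(\Q_p)$. Take $K_1=F$, and choose a primitive row vector $r\in\cO^2$ on which each $a\in F\subset B$ acts by the scalar $a$. Then $ry$ is a unit for every primitive $y\in\Z_p^2$. The function $h_0(y)=\log(ry)$ has degree $1$ and is invariant under $F^\times$ up to constants. So a cycle $C$ as above defines a class $C\otimes h_0\in H_1(Y_0,\cE/\cO)$.

Let $B=\M_2(\Q)$ and let $\mu$ be in the $\pi$-part of $H^1(Y_1,\Q)$. Its modular symbol is a harmonic function of the edge $g_p\be$, with bounded denominators. It thus defines a class on $Y_0$ with values in the measures of mass zero on $\mathbb P^1(\Q_p)$. As $H^*(Y_0,F_p)$ has no $\pi$-part, this class has a unique lift $\tilde\mu$ to the $\pi$-part of $H^1(Y_0,(\cE/\cO)^\vee)\otimes\Q$. Put
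\[J(\mu,C)=\langle\tilde\mu,C\otimes h_0\rangle.\]

\begin{lemma}\label{mult1}
Let $C$ have type $\chi$. If $\mu$ belongs to $\pi$, then $J(\mu,C)\in\Omega\log_EP_\chi$. If $\mu$ belongs to $\pi\otimes\eta_A$, then $J(\mu,C)\in\Omega\log_EP_{\chi^{-1}}$. For suitable $C$, and suitable $\mu$ of sign $w$ belonging to $\pi$, one has $J(\mu,C)=\log_EP_\chi$.
\end{lemma}

\begin{proof}
Let $\mu$ be the class of $f_E$, and let $h_\tau(x,y)=\log(x-\tau y)$ for $\tau\in\cO$ with reduction outside $\mathbb F_p$. Darmon's indefinite integral \cite[Proposition 1.5]{BD09} gives a $\Gamma_0(M)$-invariant lift of the measure, namely
\[h\longmapsto\int(h-\deg(h)h_\tau)\,d\mu\{a\to b\}+\deg(h)\int^\tau\!\!\int_a^b\omega_{f_E}.\]
The uniqueness of the indefinite integral shows that this is a Hecke eigensymbol, so its class is $\tilde\mu$. By the definition of Darmon points, $J(\mu,C)=\log_EP_\chi$ when $C$ is the $\chi^{-1}$-weighted sum of the oriented geodesics of discriminant $Dc^2$ on $Y_0(M)$.

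Complex conjugation acts on $C\otimes h_0$ by $w$, because it has the same effect on $\fc$ as an element of $F$ of negative norm. Hence $J(\mu,C)=0$ if $\mu$ has sign $-w$. As the level varies, the classes of sign $w$ belonging to $\pi$ form the irreducible representation $\pi^p$ of $\GL_2(\hat\Q^p)$, and $\mathrm{vol}(U^p)J$ is an invariant pairing. By Frobenius reciprocity and local multiplicity one, its values lie on one $\Omega$-line. The classical pair $(\mu,C)$ corresponds to the Gross--Prasad test vector, on which the local functionals do not vanish since $(c,N)=1$ (see \cite{GP} and \cite[\S3]{CST}). So $\log_EP_\chi$ spans the space of values. Finally, multiplication by $\eta_A\circ\det$ exchanges $(\pi\otimes\eta_A,\chi)$ and $(\pi,\chi^{-1})$.
\end{proof}

\subsection{The action of Frobenius}
The next lemma is contained in \cite[Proposition 5.10]{Dar} and \cite[Proposition 1.8]{BD09} for $c=1$.

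\begin{lemma}\label{frob}
In the quadratic case, $\Fr\log_EP_\chi=e\log_EP_\chi$.
\end{lemma}

\begin{proof}
Let $J_q$ be the logarithm of the Darmon point of a Heegner form $q$ of discriminant $Dc^2$. Frobenius exchanges the roots of $q$, so $\Fr J_q=-J_{-q}$. The Atkin--Lehner involution takes $-q$ to the Heegner form $q^*(x,y)=-M^{-1}q(y,-Mx)$, whence $\Fr J_q=-w_MJ_{q^*}$. The value of $\chi$ on a form is the value of $\chi_1$ on any integer prime to $Dc$ that it represents. Thus $\Fr$ acts on $\log_EP_\chi$ by $-w_M\chi_1(-M)$.

The sign of $L(f_E,\chi_i,s)$ is $a_pw_M\chi_i(-Mp)$, where $a_p=a_p(f_E)$. For the index with sign $-1$ we get $-w_M\chi_i(-M)=a_p\chi_i(p)$. This is $e$, because $E$ was twisted by $F$ if $a_p=-1$.
\end{proof}

\section{Orbital integrals}

\subsection{An auxiliary real quadratic field}

\begin{lemma}\label{aux}
There are a real quadratic field $F'$, split at all primes dividing $N$, and a ring class character $\chi'$ of $F'$ of sign $-w$ such that
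\[\chi'^2=\eta_A\circ\Nm,\qquad\chi'_p=e^{\ord_p\Nm},\qquad L(E/F',\chi',1)\neq0.\]
Moreover, $\Ind\chi'\simeq\Ind\chi$ locally at the primes dividing $M$, and no constituent of $\Ind\chi'$ occurs in $\Omega\otimes E(\bar\Q)$.
\end{lemma}

\begin{proof}
We use the theorem of Friedberg--Hoffstein \cite{FH}: if a family of quadratic twists defined by finitely many local conditions contains a twist of sign $+1$, it contains infinitely many with non-zero central value.

In the quadratic case, consider the quadratic Dirichlet characters of parity $-w$ which agree with $\chi_2$ at the primes dividing $N$. By Theorem \ref{periods} with $\Sigma=\{\infty\}$, their twists have sign $+1$. Choose two of them, $\chi_3\neq\chi_4$, with non-zero central values, and put $\eta_{F'}=\chi_3\chi_4$ and $\chi'=\chi_3\circ\Nm$.

In the quartic case, the Frobenius at $\ell\mid M$ is a rotation in the dihedral group. So $\psi$ agrees with its conjugate at the primes above $M$. Consider the quadratic characters $\psi'$ of $A$ which have sign $-w$ at both real places, agree with $\psi$ above $M$, are unramified with value $e$ at both primes above $p$, and take opposite values at the two primes above some auxiliary split prime. Then $\Ind_A^\Q\psi'$ has dihedral image of order $8$. Its rotation subgroup defines $F'$ and $\chi'$, with the stated local properties. The sign of $L(E/A,\psi',s)=L(E/F',\chi',s)$ is $+1$ because $\Sigma=\emptyset$, so we may choose $\psi'$ with non-zero central value.

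The last assertion is the theorem of Kolyvagin and Zhang \cite[Theorem A]{Zha} that analytic rank $0$ implies rank $0$. It applies since our twists are multiplicative above $p$.
\end{proof}

Put $L_0=FF'$ and let $k$ be its third quadratic subfield. The prime $p$ is inert in $k$ and splits in $L_0/k$.

\subsection{Quartic fields and quaternary forms}
Let $L/k$ be a quadratic field extension with conjugation $x\mapsto\bar x$, and let $\T$ be the $\Q$-torus of elements of $L^\times$ whose norm to $k$ is rational. For $\alpha\in k^\times$, let $V_\alpha$ be the space $L$ with the quadratic form $Q(x)=\Tr_{k/\Q}(\alpha x\bar x)$. If $Q(x)\neq0$ put
\[\nu(x)=\alpha x\bar x/Q(x)\in k.\]
This element has trace $1$ and determines $x$ up to $\T(\Q)$.

We recall the structure of $V_\alpha$; see \cite[\S15]{KMRT}. A \emph{type} of $L$ is a pair of embeddings lying over the two embeddings of $k$. The four types form the Galois set of a quartic \'etale algebra $K$, the reflex algebra. Pairs of complementary types define a quadratic subalgebra $A_L$, the discriminant algebra of $L$. The even Clifford algebra of $V_\alpha$ is a quaternion algebra $\B\supset K$ over $A_L$, and
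\[\GSO(V_\alpha)=(\B^\times\times\mathbb G_m)/A_L^\times,\qquad\T=(K^\times\times\mathbb G_m)/A_L^\times,\]
where $K^\times\to L^\times$ is the type norm. In particular $H^1(\Q,\T)$ embeds in the Brauer group of $A_L$. So an element of $k^\times$ belongs to $\alpha\Nm(L^\times)\Q^\times$ if it does so everywhere locally.

Let $\xi$ be a finite order Hecke character of $L$ and $\theta$ its pull-back to $K$. The tensor induction of $\Ind_L^k\xi$ to $\Q$ has a basis indexed by types, which identifies it with $\Ind_K^\Q\theta$.

If $L=K_1K_2$ is biquadratic, then $K=K_1\times K_2$. Up to scaling, the $V_\alpha$ are then the quaternion algebras $B\supset K_1,K_2$ with their reduced norms, where $L$ acts by $(a\otimes b)x=ax\bar b$. In this way we regard elements of $B^\times$ as elements of $L^\times$.

\begin{lemma}\label{cm}
There are a CM extension $L_1/k$ and finite order Hecke characters $\xi_i$ of $L_i$, for $i=0,1$, with the following properties.
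\begin{enumerate}
\item The restrictions of $\xi_0$ to $F$ and $F'$ are $\chi$ and $\chi'$, and $\xi_0/\bar\xi_0$ is totally odd.
\item $\Ind_{L_0}^k\xi_0\simeq\Ind_{L_1}^k\xi_1$. We denote this representation by $\rho$.
\item The prime $p$ splits in $L_i/k$, and $\xi_{i,p}=\omega\circ\Nm$ for a character $\omega$ of $k_p^\times$ which is independent of $i$ and equals $e^{\ord_p}$ on $\Q_p^\times$.
\item In the quadratic case $L_1=K_1K_2$, where $\eta_{K_1}=\chi_1\chi_3$ and $\eta_{K_2}=\chi_2\chi_4$, and $\xi_1$ restricts to $\theta_i=\chi_i\circ\Nm$ on $K_i$.
\item In the quartic case $A_{L_1}=A$, the restriction of $\xi_1$ to $\Q$ is $\eta_A$, and $\Ind_K^A\theta=\psi\oplus\psi'$ after replacing $\psi,\psi'$ by conjugates if necessary.
\end{enumerate}
\end{lemma}

\begin{proof}
The pair $(\chi,\chi')$ is a character of $\T(\A)/\T(\Q)$ for $L_0$. To extend it to a character $\xi_0$ of finite order, we must see that it is trivial on the elements lying in the identity component of the idele class group. Since $L_0$ is totally real, this component is uniquely divisible, hence the sum of its eigenspaces under $\Gal(L_0/\Q)$. An element of $\T$ has no component in the $\eta_k$-eigenspace. The other three eigenspaces lie in the identity components for $F$ and $F'$, on which $\chi$ and $\chi'$ are trivial.

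The identity $x/\bar x=\Nm_{L_0/F}(x)\Nm_{L_0/F'}(x)/\Nm_{L_0/\Q}(x)$ shows that $\xi_0/\bar\xi_0$ is the base change of $\chi\chi'$ to $L_0$. This character is totally odd, trivial above $p$, and quadratic. It is therefore invariant under conjugation, and is the base change of a totally odd character $\eta$ of $k$. Then $\rho\otimes\eta\simeq\rho$, so $\eta$ is quadratic and $\rho$ is induced from the CM field $L_1$ that it cuts out. At $p$ the representation $\rho$ is a scalar $\omega$, which forces $\eta_p=1$. Restricting to $F'_p$ gives the value of $\omega$ on $\Q_p^\times$. This proves (1)--(3).

Computing the tensor induction of $\rho$ in two ways gives, for the reflex algebra of $L_1$,
\[\Ind_K^\Q\theta\simeq\Ind\chi\oplus\Ind\chi'.\]
In the quadratic case we take for $\eta$ the base change of $\chi_1\chi_3$. Then (4) follows, because among $\chi_1,\dots,\chi_4$ only the pair $\{\chi_i,\chi_{i+2}\}$ has product $\eta_{K_i}$.

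In the quartic case, complex conjugation acts on the two irreducible summands by the scalars $w$ and $-w$. So neither is induced from an imaginary quadratic field, and $A_{L_1}$ is a field. Complex conjugation has both eigenvalues on $\Ind_K^{A_{L_1}}\theta$, which is therefore the sum of a character in $\Ind\chi$ and a character in $\Ind\chi'$. Thus $A_{L_1}$ is a quadratic subfield of $H_\chi$. As $L_{1,p}\simeq L_{0,p}$, the prime $p$ splits in it, so it is $A$. Finally, the restriction of $\det\rho$ to $\Q$ is that of $\xi_i$ times the character of $A_{L_i}$. It is trivial for $i=0$, which gives the restriction of $\xi_1$.
\end{proof}

In (4), both fields are split at $M$, and $p$ is inert in $K_1$ and split in $K_2$. In (5), the extension $K/A$ is cut out by $\psi\psi'$. It is split above $M$, inert at the prime $\fp_1\mid p$ with $\psi(\fp_1)=-e$, and split at the other prime $\fp_2\mid p$.

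\subsection{Transfer}
Let $(L,\xi)$ be one of the pairs $(L_i,\xi_i)$. A \emph{test function} on $V_\alpha$ is a locally constant, compactly supported function $\varphi$ on the $\hat\Q^p$-points of the variety $Q\neq0$. For $\nu\in k$ of trace $1$ put
\[a_\varphi(\nu)=\xi_\infty(x)\,e^{\ord_pQ(x)}\int_{\T(\hat\Q^p)}\varphi(tx)\xi(t)\,dt\qquad\text{if }\nu=\nu(x),\]
and $a_\varphi(\nu)=0$ if there is no such $x$. If $\varphi=\otimes\varphi_\ell$, Lemma \ref{cm}(3) gives
\begin{equation}\label{product}
a_\varphi(\nu)=\omega(\nu/\alpha)\prod_{\ell\neq p}a_\ell(\nu),\qquad a_\ell(\nu)=\int_{\{y\in L_\ell^\times\,:\,\nu(y)=\nu\}}\varphi_\ell(y)\xi_\ell(y)\,dy.
\end{equation}
By the Hasse principle above, this holds for all $\nu$ if $L=L_0$, and for all $\nu$ with $\sgn\Nm\nu=\sgn\Nm\alpha$ if $L=L_1$.

For almost all $\ell$ split in $A$, the lattice $\cO_L\otimes\Z_\ell$ is isometric to $\M_2(\Z_\ell)$ and $\varphi_\ell$ is the characteristic function of $\GL_2(\Z_\ell)$. The operators $T_\fl$ then act on $\varphi_\ell$ by left or right convolution with $T_\ell$.

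\begin{proposition}\label{transfer}
Let $\varphi$ be a test function for $L_i$ and let $\delta=\pm1$. There are a finite set $S$ and finitely many test functions $\varphi_j$ for $L_{1-i}$, on spaces $V_{\alpha_j}$ with $\sgn\Nm\alpha_j=\delta$, such that
\[a_{\bt\varphi}(\nu)=\sum_ja_{\bt\varphi_j}(\nu)\]
for all $\nu$ with $\sgn\Nm\nu=\delta$ and all polynomials $\bt$ in the $T_\fl$ prime to $S$.
\end{proposition}

\begin{proof}
We may assume that $\varphi=\otimes\varphi_\ell$ and that \eqref{product} applies, since otherwise the left side vanishes. Fix $\ell\neq p$ and consider the functions
\[W(\nu)=\int_{\alpha y\bar y=\nu}\phi(y)\xi_\ell(y)\,dy\qquad(\nu\in k_\ell^\times),\]
where $\alpha\in k_\ell^\times$ and the Schwartz function $\phi$ on $L_\ell$ vary, and the measure comes from the norm one torus. Their span is a twist of the Kirillov model attached to $\rho_\ell$, so it depends only on $\rho_\ell$. Explicitly, at each prime of $k$ it consists of the locally constant functions of bounded support with prescribed germs at $0$. The germs are zero if $\rho$ is locally irreducible. If $\rho$ is locally $\omega_1\oplus\omega_2$, they are spanned by $\omega_1$ and $\omega_2$, or by $\omega_1$ and $\omega_1\cdot\ord$ when $\omega_1=\omega_2$.

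Local test functions are spanned by the products $\phi(y)b(Q(y))$ with $b\in C_c^\infty(\Q_\ell^\times)$, and for these $a_\ell(\nu)=\int_{\Q_\ell^\times}W(u\nu)b(u)\,d^\times u$. Hence each $a_\ell$ for $L_i$ is a finite sum of local integrals for $L_{1-i}$, taken on various local spaces $V_{\alpha_\ell}$.

Choose $S\ni p$ so that all data are unramified outside $S$, and there take $\alpha_\ell=1$ and the standard test function. For $\ell\notin S$, let $\varphi^{(j)}$ be the characteristic function of $\{y\in\cO_L\otimes\Z_\ell:\ord_\ell Q(y)=j\}$. Its integral is the sum of $\xi(\mathfrak a)$ over the ideals $\mathfrak a$ of $\cO_L\otimes\Z_\ell$ of norm $(\ell^j\nu)$. This is a coefficient of the Euler factor of $\rho$, so it is the same for both fields. If $\ell$ splits in $A$, the $\varphi^{(j)}$ and their central translates span the spherical Hecke algebra, and central translation does not change the integral because $\xi_\ell(\ell)=1$. So the matching commutes with $\bt$.

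Now expand the product \eqref{product}. Each term is attached to a collection $(\alpha_\ell)$. Discard it unless some $\alpha_j\in k^\times$ with $\sgn\Nm\alpha_j=\delta$ lies in $\alpha_\ell\Nm(L_{1-i,\ell}^\times)\Q_\ell^\times$ for all $\ell\neq p$. A discarded term vanishes at every $\nu$ under consideration, for every $\bt$. For the other terms, multiplication by suitable elements of $L_{1-i,\ell}^\times$ carries the local test functions to $V_{\alpha_j}$. This changes the integrals by a constant, which we absorb in $\varphi_j$. We conclude by \eqref{product} for $L_{1-i}$.
\end{proof}

\subsection{Two limits}
Let $\nu_1,\nu_2$ be the real conjugates of $\nu$, and let $\cQ_{s-1}$ be the Legendre function of the second kind. For a function $a$ on the elements of trace $1$ put $a_n(\nu)=e^na(\nu)\mathbf 1[\ord_p\nu\ge-n]$ and
\[\cN_n(a)=\sum_{\nu\gg0}a_n(\nu)\otimes\nu\in\Omega\otimes k^\times,\qquad G_n(a)=\lim_{s\to1^+}\sum_{\nu_1>1}a_n(\nu)\,\cQ_{s-1}(\nu_1-\nu_2).\]
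For $a=a_\varphi$ the first sum is finite.

\begin{definition}
Put $\cL_{+}(a)=\lim_n\log\cN_n(a)$. If $G_n(a)=\ln|\lambda_n|$ with $\lambda_n\in\Omega\otimes(\bar\Q\cap\R)^\times$, put $\cL_{-}(a)=\lim_n\log\lambda_n$.
\end{definition}

The element $\lambda_n$ is unique, since $\ln|\cdot|$ is injective on $(\bar\Q\cap\R)^\times\otimes\Q$. So $\cL_\delta$ is linear on the space of functions for which it is defined, and depends only on the values at the $\nu$ with $\sgn\Nm\nu=\delta$.

Return to the situation of \S\ref{cycles}, with $L=K_1K_2$. Write $m,m'$ as twisted averages over the tori of compactly supported functions $\phi,\phi'$, and put $\varphi(x)=\int\phi(xg)\phi'(g)\,dg$. Every test function arises in this way. Applying $T_\ell$ to $m$ or to $m'$ has the same effect on $a_\varphi$ as applying it to $\varphi$. For $x\in B^\times$ we have
\begin{equation}\label{unfold}
\mathbf m_n(x):=\sum_{g\in\Q^\times\backslash\hat B^\times/U^pU_0}C(xg)\,C'_n(g)=\kappa\,\xi_\infty(x)\,a_{\varphi,n}(\nu(x)),
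\end{equation}
where $C(g)$ and $C'_n(g)$ denote multiplicities. Away from $p$ this is a change of variables. At $p$ the sum contributes $e^{n+\ord_p\det x}\mathbf 1[\dist(o,x\cA)\le n]$. If $r$ is a primitive row eigenvector of $K_1$ and $r'=\Fr r$, then up to a unit
\[\nu(x)=\frac{(rxy_+)(r'xy_-)}{\det(xy_+,xy_-)},\]
and so $\dist(o,x\cA)=-\ord_p\nu(x)$.

\section{Intersections of closed geodesics}

In this section $L=L_0$ and $B\supset F,F'$. Let $m,m'$ be projected, of types $\chi,\chi'$, with test function $\varphi$. Let $\mu\in H^1(Y_1)$ be the class $\gamma\mapsto\gamma\cdot C'_+$, and put $J=J(\mu,C)$. If $B$ is a division algebra, it ramifies at a prime not dividing $N$. In that case $\mu=0$, and we put $\tilde\mu=0$ and $J=0$.

\begin{theorem}\label{real}
For $\delta=\pm1$ we have $\cL_\delta(a_\varphi)=\kappa\,(J-\delta e\Fr J)$.
\end{theorem}

\subsection{An algebraic invariant}
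Write $C=\sum m_i\,I_i\times\{g_i\}$, where $I_i$ is the segment of $\fc$ from a generic point $z_i$ to $\varepsilon_iz_i$ and $\varepsilon_i$ is a unit of $F$ of norm $1$. Similarly write $C'_n=\sum m'_j\,I'_j\times\{g'_j\}$, with $I'_j\subset\fc'$ and units $\varepsilon'_j$ of $F'$. A projector kills $H_1(Y_0)$ and $H_0(Y_0)$. So both cycles are null-homologous, and both have weighted length zero on every component. Hence there are $1$-chains $\beta,\beta'$, with coefficients in the units of $F$ and $F'$ modulo $\pm1$, such that
\[\partial\beta=\sum m_i[z_i,g_i]\otimes\varepsilon_i,\qquad\partial\beta'=\sum m'_j[z'_j,g'_j]\otimes\varepsilon'_j.\]
Take them in general position and define
\[\Lambda_n=\sum_{i,j}\sum_xm_im'_j\,(I_i\cdot xI'_j)\otimes x\ -\ \beta\cdot C'_n\ -\ C\cdot\beta'\ \in\ \Omega\otimes L_0^\times,\]
where $x$ runs over $B_+^\times\cap g_iU^pU_0g_j'^{-1}$. Every closed geodesic has intersection number zero with $C$ and with $C'_n$. Therefore:
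\begin{equation}\label{const}
\text{multiplying $x$ by a factor depending only on $i$, or only on $j$, does not change $\Lambda_n$.}
\end{equation}

\subsection{A $p$-adic limit formula}

\begin{lemma}\label{padic}
We have $\lim\log\Lambda_n=J$ and $\lim\log\bar\Lambda_n=-e\Fr J$.
\end{lemma}

\begin{proof}
Taking coordinates in a $\Q$-basis of $\Omega$ and multiplying by an integer independent of $n$, we may assume that $m$, $m'$ and $\tilde\mu$ are integral. The relations \eqref{paths} persist, and $C$ is integrally null-homologous because $H_1(Y_0,\Z)$ is torsion-free.

Let $\cO_n=\cO/p^{n+1}$. For a vertex $v$, let $\cE_n(v)\subset\cE/p^{n+1}$ consist of the elements whose value at a primitive vector of a lattice in the class $v$ depends only on that vector modulo $p^{n+1}$. These modules form a local system on $Y_0$, whose dual sits in an exact sequence
\[0\to\cO_n\cdot\deg\to\cE_n^\vee\to\cO_n[\text{paths of length $n+1$ from }v]\to0.\]
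The cohomology of the last term is that of $Y_{n+1}$. By the definition of the measure, $\tilde\mu$ maps to $\mathrm{last}^*\mu$ in it.

Label the ends of $\cA$ so that, for $b\in F'$, the matrix $\bar b$ acts on $y_+$ by the scalar $b$. (By \eqref{paths}, the labelling affects $J$ only by a sign.) Let $\mathrm{ev}$ be evaluation at $y_+$. Then $\varepsilon_i^{-1}h_0-h_0=\log\varepsilon_i$ and $\varepsilon_j'^{-1}\mathrm{ev}-\mathrm{ev}=\log\varepsilon'_j\cdot\deg$. Hence
\[\tilde C=\sum m_iI_i\otimes h_0-(\log\beta)\otimes1,\qquad\tilde C'=\sum m'_jI'_j\otimes\mathrm{ev}-(\log\beta')\otimes\deg\]
are cycles with coefficients in $\cE_n$ and $\cE_n^\vee$. The functional $\mathrm{ev}$ maps to the path from $v$ towards $y_+$, so $\tilde C'$ maps to $\mathrm{last}^*C'_+$. It follows that $\tilde\mu$ and the Poincar\'e dual of $\tilde C'$ differ by a class in $H^1(Y_0,\cO_n\cdot\deg)$. Such a class pairs with $\tilde C$ through $\deg\tilde C=C$, and so gives zero. As $\tilde\mu$ kills constants, we obtain
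\[J\equiv\tilde C\cdot\tilde C'=\sum_{i,j,x}m_im'_j(I_i\cdot xI'_j)\log(rxy_+)-\log(\beta\cdot C'_n)-\log(C\cdot\beta')\pmod{p^{n+1}}.\]
The map $x\mapsto rxy_+$ is a constant multiple of the embedding $L_0\subset F_p$. By \eqref{const}, the right side is $\log\Lambda_n$.

Now repeat the argument with $y_-$. By \eqref{paths} the cycle $C'_n$ is unchanged and $\mu$ becomes $-e\mu$. The map $x\mapsto rxy_-$ is a multiple of $x\mapsto\Fr\bar x$. Hence $\Fr\log\bar\Lambda_n\to-eJ$.
\end{proof}

\subsection{Expression by orbital integrals}

\begin{lemma}\label{arch}
We have $\cN_n(a_\varphi)=\kappa(\Lambda_n+\bar\Lambda_n)$ and $G_n(a_\varphi)=\kappa\ln|\sigma(\Lambda_n-\bar\Lambda_n)|$, where $\sigma\in\Gal(L_0/\Q)$ is independent of $n$.
\end{lemma}

\begin{proof}
Change real coordinates on the left and on the right so that $\fc$ and $\fc'$ become the imaginary axis. The entries $x_{ij}$ of $x\in B_+^\times$ are then constant multiples of its four real conjugates, and
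\[\{\nu_1,\nu_2\}=\{x_{11}x_{22}/\det x,\ -x_{12}x_{21}/\det x\}.\]
The geodesic $x\fc'$ runs from $x_{12}/x_{22}$ to $x_{11}/x_{21}$. It meets $\fc$ exactly when $\nu\gg0$, and then the intersection number is $\sgn(x_{11}x_{21})$ up to a fixed sign. Otherwise their distance $d$ satisfies $\cosh d=|\nu_1-\nu_2|$.

Since $\xi_0/\bar\xi_0$ is totally odd, $\xi_{0,\infty}$ involves the sign of exactly one of $x_{11},x_{22}$ and exactly one of $x_{12},x_{21}$. So on each of the regions $\nu\gg0$, $\nu_1>1$, $\nu_2>1$ it is a constant multiple of $\sgn(x_{11}x_{21})$. By \eqref{unfold}, on each region
\begin{equation}\label{region}
\mathbf m_n(x)\sgn(x_{11}x_{21})=\kappa\,a_{\varphi,n}(\nu(x)).
\end{equation}
Sums over pairs of geodesics in $C$ and $C'_n$ unfold to sums over $x\in F^+\backslash B_+^\times/F'^+$ with weight $\mathbf m_n(x)$. Each value of $\nu$ occurs twice.

For the first formula take the norm of $\Lambda_n$ to $k$. The units disappear, and $x\bar x$ is a constant times $\Nrd(x)\nu(x)$. As $\Nrd(x)$ is the quotient of a number depending on $i$ by a number depending on $j$, the formula follows from \eqref{const} and \eqref{region}.

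For the second formula, let $g_s$ be the kernel on $Y_0$ obtained by summing $\cQ_{s-1}(\cosh\dist)$ over the group, for $s>1$. It satisfies $\Delta g_s=s(s-1)g_s$ off the diagonal and has singularity $-\ln\dist$ along it. As $s\to1$, the function $(s-1)g_s$ tends to a constant on each component \cite[II.2]{GZ86}. We compute in two ways the limit as $s\to1$ of
\[X(s)=\int_C\int_{C'_n}\frac{\partial g_s}{\partial n'},\]
where $n'$ is the normal to $C'_n$ and both integrals are for arc length.

Since $C'_n$ is a boundary, there is a compactly supported function $W$, locally constant off $C'_n$, whose increment along a path $\gamma$ is $\gamma\cdot C'_n$. By Green's formula, the inner integral at $z$ is, up to a fixed sign, $2\pi W(z)-s(s-1)\int Wg_s(z,\cdot)$. The second term tends to a locally constant function, whose integral over $C$ vanishes. So $X(s)\to\pm2\pi\int_CW$. Define homomorphisms $L_0^\times\to\R$, ignoring the constants in the $x_{ij}$, by
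\[\lambda(x)=\tfrac12\ln\Bigl|\frac{x_{11}x_{12}}{x_{21}x_{22}}\Bigr|,\qquad\lambda'(x)=\tfrac12\ln\Bigl|\frac{x_{11}x_{21}}{x_{12}x_{22}}\Bigr|.\]
The point $\fc\cap x\fc'$ has arc length coordinate $\lambda(x)$, up to a constant. The length of $I_i$ is $\lambda(\varepsilon_i)$, and $\lambda(\varepsilon'_j)=0$. The jumps of $W$ along $I_i$ sum to zero, so
\[\int_{I_i}W=W(z_i)\lambda(\varepsilon_i)-\sum_{j,x}m'_j(I_i\cdot xI'_j)\lambda(x).\]
Moreover $\sum m_iW(z_i)\lambda(\varepsilon_i)=\lambda(\beta\cdot C'_n)$. Hence $\int_CW=-\lambda(\Lambda_n)$.

Next we unfold $X(s)$. The integral over $x\fc'$ of the normal derivative of $\cQ_{s-1}(\cosh\dist(z,\cdot))$ is an odd function of $y=\sinh\varrho$, where $\varrho$ is the signed distance from $z$ to $x\fc'$. Its integral over $\fc$ therefore vanishes if the geodesics cross. For $y>0$ it is a decaying solution of $((1+y^2)u')'=s(s-1)u$, hence a multiple of
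\[y^{-s}\,{}_2F_1\bigl(\tfrac s2,\tfrac{s+1}2;s+\tfrac12;-y^{-2}\bigr).\]
If the geodesics are at distance $d$, then $|y|=\sinh d\cosh t$ along $\fc$. Integrating termwise in $t$ for large $d$, and continuing analytically, gives a multiple of
\[(\sinh d)^{-s}\,{}_2F_1\bigl(\tfrac s2,\tfrac s2;s+\tfrac12;-\sinh^{-2}d\bigr).\]
So the double integral is $\pm b(s)\cQ_{s-1}(\cosh d)$, with $b$ continuous for $s\ge1$. At $s=1$ the solution is $2\arctan(1/y)$, because it jumps by $2\pi$ at $y=0$. Its integral is $2\pi\ln\coth(d/2)=2\pi\cQ_0(\cosh d)$, so $b(1)=2\pi$. The sign is the side of $x\fc'$ on which $\fc$ lies, which is $\sgn(x_{22}x_{21})$ up to a fixed sign.

Let $S_\pm(s)$ be the sum of $\mathbf m_n(x)\sgn(x_{11}x_{21})\cQ_{s-1}(|\nu_1-\nu_2|)$ over the non-crossing $x$ with $\pm x_{11}x_{22}>0$. We have shown that $S_+-S_-\to\pm\lambda(\Lambda_n)$. Now exchange the roles of the two cycles. The relevant side becomes $\sgn(x_{11}x_{21})$, and we get $S_++S_-\to\pm\lambda'(\Lambda_n)$. All these signs are independent of $n$. By \eqref{region}, $G_n(a_\varphi)$ is a rational multiple of the limit of $S_+$ or of $S_-$. Since $\lambda+\lambda'=\ln|x_{11}/x_{22}|$ and $\lambda-\lambda'=\ln|x_{12}/x_{21}|$, the second formula follows.
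\end{proof}

\begin{proof}[Proof of Theorem \ref{real}]
Combine the two lemmas. The group $\Gal(L_0/\Q)$ is generated by $\Fr$ and $x\mapsto\bar x$, so $\sigma$ changes the limit $J+e\Fr J$ at most by a sign.
\end{proof}

\section{Heegner points}

Now let $L=L_1$. Put $\delta=-1$ in the quadratic case and $\delta=+1$ in the quartic case.

\begin{theorem}\label{heegner}
Let $\varphi$ be a projected test function on a space $V_\alpha$ with $\sgn\Nm\alpha=\delta$. Then $\cL_\delta(a_\varphi)=\kappa\log_ER$ for a point $R\in\cM$ which does not change if a further projector is applied. If $L'(E/F,\chi,1)=0$, then $R=0$. Otherwise $R\neq0$ for some $\alpha$ and $\varphi$.
\end{theorem}

\subsection{The quadratic case}\label{quadratic}
Here $V_\alpha$ is an indefinite quaternion algebra $B\supset K_1,K_2$, and $\varphi$ comes from projected divisors $Z,Z'_n,Z'_\pm$ on the compactifications $X_j$ of the $Y_j$. They have degree zero on each component. Also $Z=\mathrm{div}(u)$ is principal, as $\Jac X_0$ has no $\pi$-part. Replacing the fixed point $z_2$ of $K_2$ by its conjugate if necessary, we may assume that $xz_2$ lies in the half plane of $z_1$ exactly when $\nu_1(x)>1$. Then $\cosh\dist(z_1,xz_2)=\nu_1-\nu_2$. By \eqref{unfold} and the formula for the archimedean N\'eron symbol \cite[II.2]{GZ86},
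\begin{equation}\label{green}
G_n(a_\varphi)=\kappa\lim_{s\to1}g_s(Z,Z'_n)=-\kappa\ln|u(Z'_n)|.
\end{equation}
The value $u(Z'_n)$ is algebraic. We must find the $p$-adic limits of its logarithm and of the logarithm of its complex conjugate.

We use the standard geometry of $X_0$ and $X_1$ at $p$; see \cite{Buz} and \cite{Kas}. The curve $X_0$ has good reduction. Let $X^{\mathrm{ord}}$ be the complement of its supersingular residue discs. The canonical subgroup embeds $X^{\mathrm{ord}}$ in $X_1$, and the quotient by it is a finite flat lift $\Phi$ of Frobenius, of degree $p$. The divisor $Z$ has supersingular reduction and the $Z'_n$ are ordinary. At a CM point for $K_2$, the two edges of $\cA$ are the kernels of the two primes above $p$, and one of these is the canonical subgroup. Label the ends so that $Z'_+$ is the canonical lift of $Z'_0$. Then \eqref{paths} says that $Z'_n=(\Phi^n)^*Z'_0$.

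Let $f\in\Hom_\Q(\Jac X_1,E)$. Since $X^{\mathrm{ord}}$ has good reduction, there is an invertible analytic function $u_f$ on it such that $f(y-y')$ has Tate parameter $u_f(y)/u_f(y')$ for $y,y'$ in one component. Let $\res(f)$ be the divisor of the reduction of $u_f$. It is supported on the supersingular points, and is the character induced by $f$ on the toric part of $\Jac X_1$. So $\res$ is injective and Hecke equivariant. Its image is fixed by Frobenius, because $E$ is split multiplicative. By the theorems of Jacquet--Langlands and Faltings, $\Hom_\Q(\Jac X_1,E)\otimes\Q$ has the same dimension as the $\pi$-part of the supersingular module. Thus there is a unique $f_Z$, with coefficients in $\Omega$, such that $\res(f_Z)$ is the reduction of $Z$.

\begin{lemma}\label{ordinary}
We have $\lim\log u(Z'_n)=\log_Ef_Z(Z'_+)$.
\end{lemma}

\begin{proof}
We may assume that all coefficients are integers. The reduction of $u/u_{f_Z}$ has trivial divisor. So this function is locally constant times $1+h$, with $|h|<1$ for the supremum norm. As $\Phi$ reduces to Frobenius, the norm of $1+h$ under $\Phi$ is $1+h'$ with $|h'|\le\max(|p||h|,|h|^p)$. Hence $(1+h)(Z'_n)\to1$.

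On $X_1$, the operator $\Phi^*$ replaces an edge by the $p$ edges preceding it. Since $\pi_p$ is Steinberg, $f_Z\circ\Phi^*=f_Z$. Therefore $\log u_{f_Z}(Z'_n)=\log_Ef_Z(Z'_+)$ for every $n$.
\end{proof}

Put $R=f_Z(Z'_+)$. By Shimura reciprocity it lies in the sum of the $\chi_2$- and $\chi_4$-eigenspaces. The second is zero by Lemma \ref{aux}. So $R\in\cM$, and complex conjugation gives $\bar R=wR$.

Now apply Lemma \ref{ordinary} to the complex conjugate divisors. Complex conjugation and a Frobenius at $p$ differ by an element of $\Gal(\bar\Q/K_1)$, which acts on $Z$ by $\chi_1(-p)=-ew$. Hence $f_{\bar Z}=-ewf_Z$. Conjugation exchanges the primes of $K_2$ above $p$, so the canonical lift of $\overline{Z'_0}$ is $\overline{Z'_-}$. By \eqref{paths},
\[f_{\bar Z}(\overline{Z'_-})=(-ew)(-e)\bar R=R.\]
The two limits therefore agree, and \eqref{green} gives $\cL_-(a_\varphi)=\kappa\log_ER$.

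The reduction of $Z$ is the cycle of type $\theta_1$ defined by $m$ on the definite algebra obtained from $B$ by changing the invariants at $p$ and $\infty$ \cite{CV}. By Theorem \ref{periods}, $R\neq0$ implies $L(E,\chi_1,1)\neq0$ and $L'(E,\chi_2,1)\neq0$, that is, $L'(E/F,\chi,1)\neq0$. Conversely, assume this and take $B=\M_2(\Q)$. Recall that $L(E,\chi_3,1)L(E,\chi_4,1)\neq0$. By Theorem \ref{periods}(1), the equivariant map $m\mapsto f_Z$ is non-zero, hence surjective as the level varies. By Theorem \ref{periods}(2), $f(Z'_+)\neq0$ for some $f$ and $m'$. This proves Theorem \ref{heegner} in the quadratic case.

\subsection{The quartic case}
We may take $\alpha\gg0$. Then $V=V_\alpha$ is positive definite, and $\B$ is totally definite over $A$. Since $p$ splits in $L/k$, we can identify $V_p$ with $\M_2(\Q_p)$ so that $\B_p^\times=\GL_2(\Q_p)^2$ acts by $x\mapsto b_1x\bar b_2$, where $\bar b_2$ is the adjugate. We arrange that $K_{\fp_1}^\times$ fixes $o$ and that $K_{\fp_2}$ is diagonal, with $y_+,y_-$ the standard basis. Let $r$ be a primitive row eigenvector of $K_{\fp_1}$, and let $\tau$ be the point of the $p$-adic upper half plane given by its kernel. The forms $rxy_+$ and $\Fr(rxy_-)$ are multiples of two embeddings $L\to F_p$ which agree on $k$. We choose $r$ so that they extend the fixed embedding of $k$.

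We use the \v Cerednik--Drinfeld theorem in the following form; see \cite{BD98} and \cite[\S4]{Mok11}. Let $X/A$ be a Shimura curve for the algebra obtained from $\B$ by changing the invariants at $\fp_1$ and at one real place. Its $\C_p$-points are classes $[\tau',g]$ with $g\in\hat\B^\times$. Let $\Theta$ be a form on $\B$ belonging to $\pi_A$, of level $U_1$ at $\fp_1$. It defines measures $\mu_g$ on $\mathbb P^1(\Q_p)$: if $g_{\fp_1}=1$ and $b\in\B_{\fp_1}^\times$, the ball of the edge $b\be$ has mass $\Theta(gb)$. These forms correspond bijectively to the elements $f_\Theta\in\Omega\otimes\Hom_A(\Jac X,E)$, and
\begin{equation}\label{CD}
\log_Ef_\Theta([\tau_1,g]-[\tau_2,g])=\int\log\frac{t-\tau_1}{t-\tau_2}\,d\mu_g(t).
\end{equation}
The points $[\tau,g]$ are CM points for $K$, on which $\Gal(\bar\Q/K)$ acts through left multiplication by $\hat K^\times$.

Write $\varphi=\bt\varphi_0$, with $\varphi_0$ still projected. Averaging against $\xi$ does not change $a_\varphi$, so we may assume that $\varphi_0$ transforms by $\eta_A$ under $\hat\Z^{p,\times}$. For a $\Z_p^\times$-invariant $\Psi\in C_c^\infty(\GL_2(\Q_p))$ put
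\[\Theta_\Psi(g)=\sum_{x\in V}(\varphi_0\otimes\Psi)(g^{-1}x).\]
This is a form on $\B$ with central character $\eta_A\circ\Nm_{A/\Q}=1$. The form $\Theta=\Theta_{\mathbf 1_{U_1}}$ belongs to $\pi_A$, and $\Theta_{\mathbf 1_{U_0}}=0$. Translating at $\fp_2$, we get
\begin{equation}\label{vanish}
\Theta_\Psi=0\quad\text{whenever $\Psi$ is left $U_0$-invariant.}
\end{equation}

Let $\sum m_i[g_i]$ be the result of applying $\bt$ to the average of $\theta^{-1}(t)[t]$ over $t\in K^\times\backslash\hat K^\times$. By weak approximation in $K$ we may take $g_{i,p}=1$. Since there is no $\pi$-part at level $U_0$ at $\fp_1$,
\begin{equation}\label{null}
\sum m_i[g_i]=0\quad\text{in }\Omega[\B^\times\backslash\hat\B^\times/U^p(U_0\times U_1)].
\end{equation}
Put $R=f_\Theta(\sum m_i[\tau,g_i])$. This is a Heegner point for $\theta$. By Lemmas \ref{cm} and \ref{aux} it lies in the $\psi$-eigenspace. Hence $R\in\cM$ and $\Fr R=\psi(\fp_1)R=-eR$. (We localize $R$ above $\fp_1$. This is harmless, because $\cM$ is stable under $\Gal(\bar\Q/\Q)$.)

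\begin{lemma}
We have $\cL_+(a_\varphi)=\kappa\log_ER$.
\end{lemma}

\begin{proof}
For left $U_0$-invariant $\Psi$, let $\Lambda(\Psi)\in\Omega\otimes L^\times$ be the average over $t\in K^\times\backslash\hat K^\times$ of
\[\theta^{-1}(t)\sum_{x\in V}(\varphi\otimes\Psi)(t^{-1}x)\otimes x.\]
This expression is $K^\times$-invariant by \eqref{vanish}. So $\Lambda$ is well defined, and translating $\Psi$ by $t\in K_{\fp_2}^\times$ multiplies it by $\theta(t)=e^{\ord_p\det t}$.

Let $\Delta_n=\smallmat100{p^n}$ and let $\Psi_n$ be the characteristic function of $U_0\Delta_nU_1$. Thus $\Psi_n(x)=1$ if and only if $\ord_p\det x=n$ and $x\be$ is the $(n+1)$-st edge of a path from $o$. The set of $t\in\T(\Q_p)$ with $\Psi_n(tx)=1$ is one coset of the maximal compact subgroup if $\dist(o,x\cA)\le n$, and is empty otherwise. So the orbital integral of $\Psi_n$ is the local factor that occurred in \eqref{unfold}. We claim that
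\begin{equation}\label{normL}
\Nm_{L/k}\Lambda(\Psi_n)=\kappa\,\cN_n(a_\varphi).
\end{equation}
Indeed $\Lambda(\Psi_n)=\sum_im_i\sum_x(\varphi_0\otimes\Psi_n)(g_i^{-1}x)\otimes x$, and $x\bar x=\alpha^{-1}Q(x)\nu(x)$. The terms in $\nu(x)$ unfold to the right side. The positive rational number $Q(x)$ is a factor depending on $i$ times the positive generator of $Q(g_i^{-1}x)\hat\Z$. The first factor and $\alpha$ contribute nothing by \eqref{vanish}, and the second contributes nothing by \eqref{null}.

Next we compute the limit of $\log\Lambda(\Psi_n)$ under the embedding $rxy_+$. Group the $g_i$ according to their double cosets in \eqref{null}. In one group we have $\sum m_i=0$ and $g_i\in\gamma_igU^p(U_0\times U_1)$, where $g_p=1$ and $\gamma_i\in\B^\times$ has components $(\gamma_{i,1},\gamma_{i,2})\in U_0\times U_1$ at $p$. By \eqref{CD}, this group contributes $\int\sum m_i\log(r\gamma_{i,1}y)\,d\mu_g(y)$ to $\log_ER$. The balls of level $n+1$ correspond to the cosets $bU_1\subset U_0\Delta_nU_1$, and $xy_+$ lies in the ball of $b\be$ when $x\in bU_1$. So the integral is the limit of
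\[\sum_im_i\sum_x(\varphi_0\otimes\Psi_n)(g^{-1}x)\log(r\gamma_{i,1}xy_+).\]
The contribution of the same group to $\log\Lambda(\Psi_n)$ is this sum with $xy_+$ replaced by $x\bar\gamma_{i,2}y_+$. For $b\in\Delta_nU_1$, both $by_+$ and $b\bar\gamma_{i,2}y_+$ are unit multiples of $y_+$ modulo $p^{n+1}$. Hence for $x\in U_0b$ the two logarithms differ, modulo $p^{n+1}$, by a constant depending only on $i$ and $b$. By \eqref{vanish} for $\mathbf 1_{U_0b}$, these constants contribute nothing. The denominators are bounded independently of $n$, so the limit is $\log_ER$.

For the embedding $rxy_-$, put $\iota=\smallmat0110$ and $\Psi_n^-(x)=\Psi_n(x\iota)$. The lattices $b^{-1}\Z_p^2$ and $\iota b^{-1}\Z_p^2$ have the same covolume and the same distance from $\cA$. So $U_0b\iota=U_0bt$ with $t$ diagonal of unit determinant, and summing over cosets gives $\Lambda(\Psi_n^-)=\Lambda(\Psi_n)$. The preceding argument applies to $\Psi_n^-$ and $y_-$, with $\Theta$ replaced by $\Theta_{\mathbf 1_{U_1\iota}}$. Now
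\[U_1\iota=\smallmat01p0\,U_1\smallmat{1/p}001.\]
The first matrix acts on $\Theta$ by $-1$, and the second multiplies the Heegner point by $e$. So this limit is $-e\log_ER$. By \eqref{normL},
\[\cL_+(a_\varphi)=\kappa(\log_ER-e\Fr\log_ER)=2\kappa\log_ER.\qedhere\]
\end{proof}

We have $L(E/K,\theta,s)=L(E/F,\chi,s)L(E/F',\chi',s)$. By Theorem \ref{periods}(2), $R=0$ if $L'(E/F,\chi,1)=0$. If $L'(E/F,\chi,1)\neq0$, the same theorem gives $R\neq0$ for some form $\Theta$ of level $U_1\times U_1$ at $p$, provided $\B$ is unramified at all finite places. It remains to obtain this algebra and this form from some $V_\alpha$ and $\varphi_0$.

As $E$ has no complex multiplication, there is a prime $\ell_0\nmid ND$, inert in $A$, with $a_{\ell_0}(E)\neq0$. Let $B_0/\Q$ be ramified at $\ell_0$ and $\infty$. Then $\B=B_0\otimes A$ is unramified at all finite places. It is the even Clifford algebra of the positive definite space $V=\{x\in\B:\bar x=x^\sigma\}$, where $\sigma$ is the conjugation of $A$ and $\B^\times$ acts by $x\mapsto bx\bar b^\sigma$. Embed $K$ in $\B$. The weights of $K^\times$ on $V$ are the four CM types of $K$, as they are on any $V_\alpha$. So $K^\times$ generates a copy of $L$ in $\mathrm{End}(V)$, and $V\simeq V_\alpha$ with $\alpha\gg0$.

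Let $\Pi$ be the twist of $\pi_A$ by a Hecke character of $A$ extending $\eta_A$. Its Asai $L$-function is $\zeta(s)L(s,\mathrm{Ad}\,\pi\otimes\eta_A)$, which has a pole at $s=1$. So $\Pi$ has a non-zero period over $\GL_2/\Q$ \cite{Fli}. By the main theorem of Flicker--Hakim \cite{FlH}, its transfer to $\B$ then has a non-zero period over $B_0^\times$, unless $\Pi_{\ell_0}$ is induced from characters trivial on $\Q_{\ell_0}^\times$. That would force the Satake parameters of $\pi_{\ell_0}$ to have square $-1$, contrary to $a_{\ell_0}(E)\neq0$.

This period is the period over the stabilizer of $1\in V$ in $\GSO(V)$, once forms are extended to $\GSO(V)$ with central character $\eta_A$. Take a function on $V\otimes\hat\Q$ supported on $\hat\Z^\times$ times a small neighbourhood of $1$. Unfolding shows that its theta sum has non-zero projection to $\pi_A$. This projection is equivariant in the function, so it is surjective. Finally, the $U_1$-biinvariant functions at $p$ are generated by $\mathbf 1_{U_1}$ under the Iwahori Hecke algebra at $\fp_1$, which acts by scalars on the Steinberg line. So every form in $\pi_A$ of level $U_1\times U_1$ at $p$ is $\Theta$ for some projected $\varphi_0$. This completes the proof of Theorem \ref{heegner}.

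\section{The main result}

\begin{proof}[Proof of Theorem \ref{main}]
As before, $\delta=-1$ in the quadratic case and $\delta=+1$ in the quartic case. Take $B=\M_2(\Q)\supset F,F'$. Complex conjugation acts on $C'_+$ by $-w$ and reverses the orientation of $Y_1$, so the dual class $\mu$ has sign $w$. By Lemma \ref{aux} and Theorem \ref{periods}(1), its component in $\pi$ is non-zero for some $m'$. Since $\pi^p$ is irreducible, translating $m'$ and applying Hecke operators produces any class of sign $w$ belonging to $\pi$. By Lemma \ref{mult1} we can thus choose $m,m'$ with $J(\mu,C)=\log_EP_\chi$.

Transfer their test function to $L_1$ by Proposition \ref{transfer}. Then apply a high power of a projector, prime to $S$, for the finitely many spaces involved on both sides. This does not change $J(\mu,C)$. Theorems \ref{real} and \ref{heegner} give
\begin{equation}\label{final}
\log_EP_\chi-\delta e\Fr\log_EP_\chi\in\log_E\cM,
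\end{equation}
and show that this element vanishes if $L'(E/F,\chi,1)=0$. In the quadratic case it equals $2\log_EP_\chi$, by Lemma \ref{frob}. In the quartic case \eqref{final} holds for both values of $e$, and we add the two relations. In either case $P_\chi\in\cM$, because $\log_E$ is injective, and $P_\chi=0$ if $L'(E/F,\chi,1)=0$. Applying a $\Q(\chi)$-linear retraction $\Omega\to\Q(\chi)$ gives the point $\mathbf P_\chi$.

Suppose now that $L'(E/F,\chi,1)\neq0$. Theorem \ref{heegner} provides a test function for $L_1$ with $R\neq0$. Transfer it to $L_0$ and apply a projector as before. By Theorem \ref{real}, some $J(\mu,C)$ with $C$ of type $\chi$ is non-zero. By Lemma \ref{mult1}, one of $P_\chi$ and $P_{\chi^{-1}}$ is non-zero. They are conjugate under $\Gal(\Q(\chi)/\Q)$ acting on the coefficients, so $P_\chi\neq0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Fix either modular symbol. For every character $\chi$ of $G_c^+$, primitive or not, the logarithm of $P_{c,\chi}=\sum_\sigma\chi^{-1}(\sigma)P_c^\sigma$ is a value $J(\mu,C)$ with $\mu$ in $\pi$ and $C$ of type $\chi$. By Lemma \ref{mult1}, $P_{c,\chi}$ is a multiple of the point attached to the underlying primitive character. So it is global by Theorem \ref{main}, and hence so is
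\[P_c^\sigma=|G_c^+|^{-1}\sum_\chi\chi(\sigma)P_{c,\chi}.\]
If all the characters are quadratic, each $P_{c,\chi}$ lies in the $\chi$-eigenspace. The same formula then shows that $\sigma$ takes $P_c$ to $P_c^\sigma$.
\end{proof}

\end{document}
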